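\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eqd}{\overset{d}{=}}

\title{Approximate Modularity: Sharp and Nearly Sharp Kalton Constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A set function is linear exactly when it satisfies the modularity equation. Kalton and Roberts showed that this characterization is stable: if the equation holds up to an error $\epsilon$, then the function is within $O(\epsilon)$ of a linear function, regardless of the number of items. We study the best constants in this statement.

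When the equation is assumed for all pairs of sets, we reduce the constant from $12.65$, due to Feige, Feldman and Talgam-Cohen, to $2$, and show that it is at least $3/2$. When it is assumed only for disjoint pairs, we show that the best constant is exactly $3$; it was known to lie between $3/2$ and $18.71$. The same arguments bound the original Kalton--Roberts constant by $4$, and prove the conjecture of Brudnyi and Kalton that the Whitney constant for affine approximation on a cube is at most $2$. Our upper bounds use fixed points of distributional recursions in place of expander graphs.
\end{abstract}

\section{Introduction}

Let $U$ be a finite set of items. A set function $f:2^U\to\R$ is \emph{linear} if it has the form $f(S)=c_0+\sum_{i\in S}c_i$, and \emph{additive} if moreover $c_0=0$. Linear functions are easy to store, learn and optimize. Functions that come from data are at best approximately linear, and there is more than one way to make this precise.

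One way is global: $f$ is \emph{$\Delta$-linear} if some linear $g$ satisfies $|f(S)-g(S)|\le\Delta$ for all $S$. Another is local, and asks that
\begin{equation}\label{eq:mod}
|f(A)+f(B)-f(A\cup B)-f(A\cap B)|\le\epsilon .
\end{equation}
The function is \emph{$\epsilon$-modular} if \eqref{eq:mod} holds for all $A,B$, and \emph{weakly $\epsilon$-modular} if it holds for all disjoint $A,B$. The global condition plainly implies the local ones. Kalton and Roberts~\cite{KR} proved the converse, with a loss that does not depend on $|U|$. This paper concerns the size of that loss.

\subsection{Our results and techniques}

\paragraph{Kalton constants}
Following Feige, Feldman and Talgam-Cohen~\cite{FFT}, the \emph{strong Kalton constant} $K_s$ is the least number such that every $\epsilon$-modular function is $K_s\epsilon$-linear. The \emph{weak Kalton constant} $K_w$ is defined in the same way for weakly $\epsilon$-modular functions. It was shown in~\cite{FFT} that $1\le K_s<12.65$.

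\begin{theorem}[Upper and lower bounds, strong Kalton]\label{thm:strong}
Every $\epsilon$-modular function is $2\epsilon$-linear. Moreover, $3/2\le K_s\le 2$.
\end{theorem}

For the weak constant, \cite{FFT} gives $3/2\le K_w<24$, and recent work of Ho and Kania~\cite{HK} implies $K_w\le 18.70835$. We determine its value.

\begin{theorem}[Exact value, weak Kalton]\label{thm:weak}
Every weakly $\epsilon$-modular function is $3\epsilon$-linear, and no smaller constant suffices. That is, $K_w=3$.
\end{theorem}

The upper bound on $K_s$ comes from another sharp result. Write $\one_A$ for the indicator vector of $A$. We say that $f$ has \emph{exchange error} at most $\epsilon$ if
\[
|f(A)+f(B)-f(A')-f(B')|\le\epsilon\qquad\text{whenever }\one_A+\one_B=\one_{A'}+\one_{B'}.
\]

\begin{theorem}[Exact value, exchange error]\label{thm:exchange}
Every function with exchange error at most $\epsilon$ is $\epsilon$-linear. The factor $1$ is best possible.
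\end{theorem}

The upper bounds in earlier work split sets into pieces and recombine the pieces along an expander, which has to cope with every possible pattern of occurrences of an item. We only cope with random patterns, and this reduces the task to solving a recursion on probability distributions. Our lower bounds average Pawlik's example~\cite{Pawlik} over many scales, which doubles its distance from the linear functions.

\paragraph{Additive approximation and Whitney constants}
In its original form, the Kalton--Roberts theorem assumes $f(\emptyset)=0$ and asks for an additive approximation. Let $K$ be the best constant for that problem. The best known bounds were $K\ge3$, by Gnacik, Guzik and Kania~\cite{GGK}, and $K\le18.70835$~\cite{HK}.

\begin{theorem}[Upper bound, Kalton--Roberts]\label{thm:additive}
Let $f$ be a weakly $\epsilon$-modular function on an algebra of sets, with $f(\emptyset)=0$. Then $f$ is uniformly within $4\epsilon$ of a finitely additive signed measure. Hence $K\le4$.
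\end{theorem}

Our last result is the bound conjectured by Brudnyi and Kalton~\cite{BK}. They proved it with $802$ in place of $2$, and Bondarenko, Prymak and Radchenko~\cite{BPR} proved it with $73$.

\begin{theorem}[Whitney constant of the cube]\label{thm:whitney}
For every $d$ and every continuous $f:[0,1]^d\to\R$ there is an affine function $\ell$ with
\[
\max_x|f(x)-\ell(x)|\le 2\max_{x,y}\Bigl|f(x)+f(y)-2f\bigl(\tfrac{x+y}{2}\bigr)\Bigr| .
\]
\end{theorem}

We do not determine $K_s$ or $K$. Their exact values, now confined to $[3/2,2]$ and $[3,4]$ respectively, remain open.

\subsection{Additional related work}

The first upper bound was $K\le44.5$~\cite{KR}. Better expanders gave $K\le38.8$ and $K_s\le35.8$~\cite{BPR}. The later improvements~\cite{FFT,HK} intersect extremal sets before recombining them, so that only small sets of vertices need to expand. Chierichetti, Das, Dasgupta and Kumar~\cite{CDDK} studied the algorithmic side of approximate modularity, and the dual description of the distance to linearity that we use appears in their work.

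Our tools come from the study of optimization on random trees. Comparing the two independent messages that cross an edge, in order to decide its state, is an idea of Aldous~\cite{Aldous}; see~\cite{AB} for a survey of such recursions. For the weak constant we use the monomer--dimer recursion of Heilmann and Lieb~\cite{HL}. Our analysis of its limit, in Appendix~\ref{app:scalar}, adapts the computation of matching numbers of Galton--Watson trees by Bordenave, Lelarge and Salez~\cite{BLS}. We prove the case that we need.

\paragraph{Organization}
Section~\ref{sec:prelim} reduces the problem to a statement about one random set. The upper bounds on the Kalton constants are in Section~\ref{sec:upper}, and the lower bounds are in Section~\ref{sec:lower}. Theorem~\ref{thm:whitney} is proved in Section~\ref{sec:whitney}.

\section{Preliminaries}\label{sec:prelim}

Distances between set functions are measured in the maximum norm.

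\subsection{The odd extension}

Add a new item $\star$, and let $V=U\cup\{\star\}$. In this section and the next, $\bar S$ denotes $V\setminus S$. The \emph{odd extension} of $f:2^U\to\R$ is the function on $2^V$ given by
\[
F(S)=\begin{cases} f(S)&\text{if }\star\notin S,\\ -f(\bar S)&\text{if }\star\in S.\end{cases}
\]
It satisfies $F(\bar S)=-F(S)$ for every $S$. Passing to $F$ gives us this symmetry without increasing the error.

\begin{observation}\label{obs:odd}
\begin{enumerate}
\item[(a)] Suppose that $f$ has exchange error at most $\epsilon$. If every item of $V$ lies in exactly two of $S_1,\dots,S_4$, then $|\sum_{j}F(S_j)|\le\epsilon$.
\item[(b)] Suppose that $f$ is weakly $\epsilon$-modular and $f(\emptyset)=0$. If $S_1,S_2,S_3$ partition $V$, with empty parts allowed, then $|\sum_jF(S_j)|\le\epsilon$.
\end{enumerate}
\end{observation}

\begin{proof}
For (a), say that $\star$ lies in $S_3$ and $S_4$. Then $S_1,S_2,\bar S_3,\bar S_4$ are subsets of $U$ with $\one_{S_1}+\one_{S_2}=\one_{\bar S_3}+\one_{\bar S_4}$, and the sum equals $f(S_1)+f(S_2)-f(\bar S_3)-f(\bar S_4)$. For (b), say that $\star\in S_3$. The sum then equals $f(S_1)+f(S_2)-f(S_1\cup S_2)$.
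\end{proof}

\subsection{A dual characterization}

\begin{definition}
A random set $S\subseteq V$ is \emph{$p$-frequent} if $\Pr[v\in S]=p$ for every $v\in V$. The events for different items may be arbitrarily dependent.
\end{definition}

The following lemma restates for $F$ the duality of~\cite{CDDK}. Complementing sets in order to equalize frequencies is also a step in~\cite{FFT,HK}.

\begin{lemma}\label{lem:dual}
If $f$ is at distance $\Delta>0$ from the additive functions, then $\E F(S)=\Delta$ for some $p\in[0,1]$ and some $p$-frequent $S$. If $f$ is at distance $\Delta>0$ from the linear functions, then the same holds with $p=1/2$.
\end{lemma}

\begin{proof}
By duality between $\ell_\infty$ and $\ell_1$, there is $\nu:2^U\to\R$, orthogonal to the subspace in question, with $\sum_A|\nu(A)|=1$ and $\sum_A\nu(A)f(A)=\Delta$. Choose $A$ with probability $|\nu(A)|$. Put $S=A$ if $\nu(A)>0$, and $S=\bar A$ otherwise. Then $\E F(S)=\Delta$.

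Let $p=\Pr[\nu(A)<0]=\Pr[\star\in S]$. For $i\in U$, orthogonality to the additive functions gives
\[
\Pr[i\in S]=p+\sum_{A\ni i}\nu(A)=p.
\]
If $\nu$ is also orthogonal to the constants, then $p=1/2$.
\end{proof}

\subsection{Results from the literature}

Every weakly $\epsilon$-modular function is $2\epsilon$-modular \cite[Proposition~2.1]{FFT}, so
\begin{equation}\label{eq:half}
K_s\ge K_w/2 .
\end{equation}
By a standard compactness argument, a bound on $K$ for finite power sets holds for all algebras of sets \cite[Lemma~2.1]{HK}.

We also use the Schauder--Tychonoff fixed point theorem, in the following form. The Borel probability measures on a compact metric space form a compact convex set in the weak topology, and every continuous self-map of a nonempty closed convex subset has a fixed point. Each map to which we apply this sends a distribution $\lambda$ to the distribution of a continuous function of finitely many independent samples from $\lambda$ and an independent random set, or is a composition of such maps. All of these are weakly continuous.

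\section{Improved Upper Bounds}\label{sec:upper}

\subsection{Our approach}

By Lemma~\ref{lem:dual}, we need to bound $\E F(S)$ for a random set $S$. We shall write $F(S)$ as a combination of a few of the sums in Observation~\ref{obs:odd}, plus the values of $F$ on some auxiliary random sets. These values will cancel in expectation, because the auxiliary sets have matching distributions.

It may help to picture an infinite tree with an independent sample of $S$ at each vertex and an auxiliary set on each edge. Every edge contributes to its two endpoints with opposite signs. A single item sees an independent fair bit at each vertex, and has to decide which edges contain it. For the strong constant this is an orientation problem on the $3$-regular tree. For the weak constant it is a matching problem on a tree with degrees $2$ and $4$. The proofs use only the distribution of the messages passed along an edge, so no tree has to be constructed.

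\subsection{Main lemmas for upper bounds}

Our first lemma is the one behind the strong constant.

\begin{lemma}[Double covers]\label{lem:cover}
Every $\frac12$-frequent set $S$ can be coupled with random sets $A_1,A_2,A_3\subseteq V$ so that:
\begin{enumerate}
\item almost surely, every item lies in exactly two of $S,A_1,A_2,A_3$;
\item each $A_j$ has the same distribution as $\bar A_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $z,z'\in[0,1]^V$, define the vector $\psi_S(z,z')$ by
\[
\psi_S(z,z')(v)=\begin{cases}\max\{z(v),z'(v)\}&\text{if }v\in S,\\ \min\{z(v),z'(v)\}&\text{if }v\notin S.\end{cases}
\]
Let $\mathcal C$ be the set of distributions on $[0,1]^V$ in which every coordinate is uniform on $[0,1]$. It is nonempty, closed and convex. Let $Z,Z'$ be samples from some $\lambda\in\mathcal C$, independent of each other and of $S$. For every $v$ and every $t\in[0,1]$,
\[
\Pr[\psi_S(Z,Z')(v)\le t]=\tfrac12t^2+\tfrac12(2t-t^2)=t .
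\]
So the map sending $\lambda$ to the distribution of $\psi_S(Z,Z')$ preserves $\mathcal C$. Let $\lambda$ be a fixed point.

Draw $Z_1,Z_2,Z_3$ from $\lambda$, independently of each other and of $S$. For $\{j,k,l\}=\{1,2,3\}$, put
\[
W_j=\psi_S(Z_k,Z_l),\qquad A_j=\{v: Z_j(v)>W_j(v)\}.
\]
Almost surely, $Z_1(v),Z_2(v),Z_3(v)$ are distinct for every $v$. An item $v\in S$ lies in $A_j$ exactly when $Z_j(v)$ is the largest of these, which happens for one $j$. An item $v\notin S$ lies in $A_j$ exactly when $Z_j(v)$ is not the smallest, which happens for two values of $j$. This proves the first property.

The vectors $Z_j$ and $W_j$ are independent, and both have distribution $\lambda$. Interchanging them therefore preserves their joint distribution, and almost surely replaces $A_j$ by $\bar A_j$. This proves the second property.
\end{proof}

For the weak constant we work with vectors in $[0,1]^V$ in place of sets.

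\begin{definition}
Given $S\subseteq V$, the \emph{$S$-blocks} of an item $v$ are the single block $\{1,2,3,4\}$ if $v\in S$, and the two blocks $\{1,2\}$ and $\{3,4\}$ if $v\notin S$. Vectors $y_1,\dots,y_4\in[0,1]^V$ \emph{fit} $S$ if $\sum_{j\in B}y_j(v)=1$ for every item $v$ and every $S$-block $B$ of $v$.
\end{definition}

\begin{lemma}[Fitting with a common distribution]\label{lem:fit}
Let $S$ and $T$ be $\frac12$-frequent. Then $S$ can be coupled with random vectors $y_1,\dots,y_4$ that almost surely fit $S$, and $T$ with random vectors $y'_1,\dots,y'_4$ that almost surely fit $T$, so that all eight vectors have the same distribution.
\end{lemma}

The proof relies on a fact about scalar random variables, proved in Appendix~\ref{app:scalar}. We use the conventions $1/0=\infty$ and $1/\infty=0$.

\begin{claim}\label{cla:scalar}
Let $X\in[0,1]$ and $Y\in[0,\infty]$ be random variables satisfying
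\[
X\eqd\frac1{1+Y_1+\dots+Y_D},\qquad Y\eqd\frac1{X_1+\dots+X_D}.
\]
Here the $X_j$ are copies of $X$, the $Y_j$ are copies of $Y$, the variable $D$ is uniform on $\{1,3\}$, and all of these are independent. Then $Y=\infty$ almost surely.
\end{claim}

\begin{proof}[Proof of Lemma~\ref{lem:fit}]
We construct vectors that nearly fit, and then pass to a limit. Write $B_S(v,j)$ for the $S$-block of $v$ that contains $j$.

\emph{A fixed point.} Fix $\tau\in(0,1]$. We look for random vectors $X\in[0,1]^V$ and $Y\in[0,\infty]^V$ with the following property. If $X_1,\dots,X_4$ and $Y_1,\dots,Y_4$ are copies of $X$ and $Y$, independent of each other and of $S$ and $T$, then the vectors defined by
\begin{equation}\label{eq:rde}
X^{(j)}(v)=\frac1{1+\sum_{k\in B_S(v,j)\setminus\{j\}}Y_k(v)},\qquad
Y^{(j)}(v)=\frac1{\tau+\sum_{k\in B_T(v,j)\setminus\{j\}}X_k(v)}
\end{equation}
satisfy $X^{(j)}\eqd X$ and $Y^{(j)}\eqd Y$. The permutations that preserve $\{\{1,2\},\{3,4\}\}$ act transitively on the indices, so the distributions of $X^{(j)}$ and $Y^{(j)}$ do not depend on $j$. The second formula maps a distribution for $X$ to one for $Y$, and the first maps that back to one for $X$. A fixed point of the composition gives the required vectors. Note that $Y(v)\le1/\tau$ is finite.

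\emph{Vectors that nearly fit.} Define
\[
y_j(v)=\frac{Y_j(v)}{1+\sum_{k\in B_S(v,j)}Y_k(v)},\qquad
y'_j(v)=\frac{X_j(v)}{\tau+\sum_{k\in B_T(v,j)}X_k(v)} .
\]
With all operations taken coordinatewise, we have
\[
y_j=\frac{X^{(j)}Y_j}{1+X^{(j)}Y_j},\qquad y'_j=\frac{X_jY^{(j)}}{1+X_jY^{(j)}} .
\]
Here $X^{(j)}$ is independent of $Y_j$, and $X_j$ is independent of $Y^{(j)}$. Hence all eight vectors are distributed as $XY/(1+XY)$ for independent $X$ and $Y$.

In both quadruples every block sum is at most $1$. Define the \emph{shortfall} of $v$ to be its number of blocks minus the sum of its four coordinates. The expected number of blocks is $3/2$ for both $S$ and $T$. So the two quadruples have the same expected shortfall at $v$. Computing it from the first quadruple, we get
\begin{equation}\label{eq:short}
\delta_\tau(v)=\E\sum_{B}\frac1{1+\sum_{k\in B}Y_k(v)},
\end{equation}
where $B$ ranges over the $S$-blocks of $v$.

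\emph{The limit.} By compactness, we can let $\tau\to0$ along a sequence for which the distributions of $X$, of $Y$, of $(S,y_1,\dots,y_4)$ and of $(T,y'_1,\dots,y'_4)$ all converge weakly. The expressions in \eqref{eq:rde} are jointly continuous in $\tau\in[0,1]$, $X_k(v)\in[0,1]$ and $Y_k(v)\in[0,\infty]$. Since $S$ and $T$ are $\frac12$-frequent, the limits of $X(v)$ and $Y(v)$ satisfy the hypothesis of Claim~\ref{cla:scalar}. Thus $Y(v)\to\infty$ in distribution, and \eqref{eq:short} gives $\delta_\tau(v)\to0$ for every $v$.

In the limit the eight vectors still share one distribution, all block sums are at most $1$, and all expected shortfalls vanish. So every block sum equals $1$ almost surely.
\end{proof}

\subsection{Upper-bounding the weak Kalton constant $K_w$}

Throughout this subsection, $f$ is weakly $1$-modular and $f(\emptyset)=0$. Thus $F(\emptyset)=F(V)=0$. Extend $F$ multilinearly to $[0,1]^V$, so that $F(y)$ is the expected value of a set containing each $v$ independently with probability $y(v)$. Then $F(\one-y)=-F(y)$, and
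\begin{equation}\label{eq:triple}
|F(a)+F(b)+F(c)|\le1\qquad\text{whenever }a,b,c\ge0\text{ and }a+b+c=\one .
\end{equation}
To see \eqref{eq:triple}, place each item $v$ independently into one of three parts with probabilities $a(v),b(v),c(v)$, and apply Observation~\ref{obs:odd}(b).

\begin{lemma}\label{lem:cost}
If $y_1,\dots,y_4$ fit $S$, then $|F(S)+\sum_jF(y_j)|\le3$. The bound improves to $2$ if $S=V$, and to $0$ if $S=\emptyset$.
\end{lemma}

\begin{proof}
Let $a=\one-y_1-y_2$ and $b=\one-y_3-y_4$. These are nonnegative, and $a+b=\one_S$. The quantity to be bounded equals
\[
\bigl[F(y_1)+F(y_2)+F(a)\bigr]+\bigl[F(y_3)+F(y_4)+F(b)\bigr]-\bigl[F(a)+F(b)+F(\bar S)\bigr],
\]
and \eqref{eq:triple} applies to each bracket. A bracket vanishes if one of its three vectors is $0$, since the other two are then complementary. This happens in the last bracket if $S=V$, and in all three if $S=\emptyset$.
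\end{proof}

\begin{proposition}\label{pro:p}
Every $p$-frequent set $S$ satisfies $|\E F(S)|\le3+|1-2p|$.
\end{proposition}

\begin{proof}
Replacing $S$ by $\bar S$ if necessary, assume $p\le1/2$. Let $w=1/(2(1-p))$. Let $S'$ equal $S$ with probability $w$, and $V$ otherwise. Then $S'$ is $\frac12$-frequent, and so is its complement $T$. Moreover, $\E F(S')=w\,\E F(S)=-\E F(T)$.

Apply Lemma~\ref{lem:fit} to $S'$ and $T$, and let $\gamma$ be the common expected value of $F$ on the eight vectors. Each of the events $S'=V$ and $T=\emptyset$ has probability at least $1-w$, so Lemma~\ref{lem:cost} gives
\[
|w\,\E F(S)+4\gamma|\le3w+2(1-w),\qquad |-w\,\E F(S)+4\gamma|\le3w .
\]
Eliminating $\gamma$, we obtain $|\E F(S)|\le3+(1-w)/w=3+(1-2p)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:additive} and of the upper bound in Theorem~\ref{thm:weak}]
We may assume that $U$ is finite and, by scaling, that $\epsilon=1$. For Theorem~\ref{thm:weak} we may also subtract a constant so that $f(\emptyset)=0$. By Lemma~\ref{lem:dual} and Proposition~\ref{pro:p}, the distance from $f$ to the additive functions is at most $4$. For the linear functions we have $p=1/2$, so the distance is at most $3$.
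\end{proof}

\subsection{Upper-bounding the strong Kalton constant $K_s$}

\begin{proof}[Proof of the upper bounds in Theorems~\ref{thm:exchange} and~\ref{thm:strong}]
Suppose that $f$ has exchange error at most $\epsilon$ and is at distance $\Delta>0$ from the linear functions. Take a $\frac12$-frequent $S$ with $\E F(S)=\Delta$ from Lemma~\ref{lem:dual}, and sets $A_1,A_2,A_3$ from Lemma~\ref{lem:cover}. Since $F$ is odd and $A_j\eqd\bar A_j$, we have $\E F(A_j)=0$. By Observation~\ref{obs:odd}(a),
\[
\Delta=\E\bigl[F(S)+F(A_1)+F(A_2)+F(A_3)\bigr]\le\epsilon .
\]

Now let $f$ be $\epsilon$-modular. If $\one_A+\one_B=\one_{A'}+\one_{B'}$, then the two pairs have the same union and the same intersection. Two applications of \eqref{eq:mod} show that $f$ has exchange error at most $2\epsilon$. Hence $f$ is $2\epsilon$-linear.
\end{proof}

\section{Improved Lower Bounds}\label{sec:lower}

In this section complements are taken in $U$. We give the construction first, and prove the two claims about it afterwards.

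For a nonempty set $C$, define the \emph{type} of $A$ on $C$ by
\[
t_C(A)=\begin{cases}2&\text{if }C\subseteq A,\\ 0&\text{if }C\cap A=\emptyset,\\ 1&\text{otherwise.}\end{cases}
\]
Pawlik's example~\cite{Pawlik} is a function of the types of $A$ on two fixed sets. We apply the same function to types that are read from two large families of sets.

Fix an integer $L\ge1$, and let $m=2\cdot4^L$. As in the examples of~\cite{FFT}, the items are the balanced vectors:
\[
U=\Bigl\{x\in\{0,1\}^m:\sum_jx_j=m/2\Bigr\},\qquad P_j=\{x\in U:x_j=1\}.
\]
For $b\in\{0,1\}$ and $J\subseteq\{1,\dots,m\}$ with $|J|\le4^L$, let
\[
C_b(J)=\{x\in U:x_j=b\text{ for all }j\in J\}.
\]
This set is nonempty, and it is a singleton if $|J|=4^L$. Say that $J$ \emph{$b$-decides} $A$ if $t_{C_b(J)}(A)\ne1$, and let $d_b(A)$ be the least size of such a $J$.

For each \emph{scale} $k\in\{0,\dots,L-1\}$ we define a type $t_{b,k}(A)$. If $d_b(A)>4^k$, put $t_{b,k}(A)=1$. Otherwise put $t_{b,k}(A)=t_{C_b(J)}(A)$, where $J$ is any set of size at most $4^k$ that $b$-decides $A$. The choice does not matter, because for two such sets $C_b(J)\cap C_b(J')=C_b(J\cup J')$ is nonempty. Finally, for an odd function $\varphi$ on $\{-2,\dots,2\}$, let
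\[
f_\varphi(A)=\frac1L\sum_{k=0}^{L-1}\varphi\bigl(t_{1,k}(A)-t_{0,k}(A)\bigr).
\]

\begin{claim}\label{cla:scales}
Let $A_1,\dots,A_4\subseteq U$. For all but at most $8$ scales $k$, there are nonempty sets $C_0,C_1$ such that $t_{b,k}(A_i)=t_{C_b}(A_i)$ for all $i$ and $b$.
\end{claim}

\begin{claim}\label{cla:table}
Let $C_0,C_1$ be nonempty, and let $h=t_{C_1}-t_{C_0}$.
\begin{enumerate}
\item[(a)] If $\varphi(1)=1$ and $\varphi(2)=3$, then $\varphi\circ h$ is weakly $1$-modular.
\item[(b)] The function $h$ has exchange error at most $2$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of the lower bounds in Theorems~\ref{thm:strong}, \ref{thm:weak} and~\ref{thm:exchange}]
The set $P_j$ contains $C_1(\{j\})$ and is disjoint from $C_0(\{j\})$. Hence $f_\varphi(P_j)=\varphi(2)$, and likewise $f_\varphi(\bar P_j)=-\varphi(2)$. Every item lies in exactly half of the sets $P_j$, so every linear $g$ satisfies $\sum_jg(P_j)=\sum_jg(\bar P_j)$. It follows that $f_\varphi$ is at distance at least $\varphi(2)$ from the linear functions.

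Take $\varphi(1)=1$ and $\varphi(2)=3$, and let $A,B$ be disjoint. Apply Claim~\ref{cla:scales} to $A$, $B$, $A\cup B$ and $\emptyset$. Each exceptional scale violates the modularity equation by at most $12$. By Claim~\ref{cla:table}(a), every other scale violates it by at most $1$. So $f_\varphi$ is weakly $(1+96/L)$-modular, and its distance from the linear functions is at least $3$. Letting $L\to\infty$ gives $K_w\ge3$, and then \eqref{eq:half} gives $K_s\ge3/2$.

Now take $\varphi$ to be the identity. In the same way, Claim~\ref{cla:table}(b) shows that $f_\varphi$ has exchange error at most $2+64/L$, while its distance from the linear functions is at least $2$. So the factor in Theorem~\ref{thm:exchange} cannot be reduced.
\end{proof}

\subsection{Proofs of Claims~\ref{cla:scales} and~\ref{cla:table}}

\begin{proof}[Proof of Claim~\ref{cla:scales}]
Discard a scale $k$ if one of the eight numbers $d_b(A_i)$ lies in $(4^k,4^{k+1}]$. These intervals are disjoint, so at most $8$ scales are discarded.

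Fix one of the remaining scales, and fix $b$. For each $i$ with $d_b(A_i)\le4^k$, choose a set $J_i$ of size at most $4^k$ that $b$-decides $A_i$. Let $J$ be the union of the chosen sets. Then $|J|\le4^{k+1}\le4^L$, and we put $C_b=C_b(J)$. If $J_i$ was chosen, then $C_b\subseteq C_b(J_i)$, so $t_{C_b}(A_i)=t_{b,k}(A_i)$. Otherwise $d_b(A_i)>4^{k+1}\ge|J|$, and both types equal $1$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cla:table}]
Part (a) is Pawlik's observation, which we verify for completeness. We have $h(\emptyset)=0$ and $h(\bar A)=-h(A)$. So it suffices to show that $|\sum_i\varphi(h(A_i))|\le1$ for every partition $A_1,A_2,A_3$ of $U$.

On any nonempty set, the three types are a permutation of $(2,0,0)$, $(1,1,0)$ or $(1,1,1)$. Hence $|\sum_ih(A_i)|\le1$, which settles the case in which no $h(A_i)$ equals $\pm2$. If some $h(A_i)$ equals $\pm2$, then both triples contain a $0$, so both have sum $2$ and $\sum_ih(A_i)=0$. In this case $\sum_i\varphi(h(A_i))$ is the number of indices with $h(A_i)=2$ minus the number with $h(A_i)=-2$. Each of these numbers is at most $1$.

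For (b), let $\sigma=\one_A+\one_B=\one_{A'}+\one_{B'}$, and let $C$ be nonempty. It suffices to show that $t_C(A)+t_C(B)$ and $t_C(A')+t_C(B')$ differ by at most $1$. Such a sum equals $0$ exactly when $\sigma=0$ throughout $C$, and equals $4$ exactly when $\sigma=2$ throughout $C$. In these cases the two sums agree. Otherwise both lie in $\{1,2,3\}$. A sum of $3$ forces $\sigma=2$ somewhere in $C$, whereas a sum of $1$ forces $\sigma\le1$ throughout $C$. So these two values cannot both occur.
\end{proof}

\section{Affine Approximation on the Cube}\label{sec:whitney}

The link between Whitney constants and set functions goes back to~\cite{BK,BPR}. We apply it on a fine grid, which preserves the constant.

\begin{proof}[Proof of Theorem~\ref{thm:whitney}]
Let $\omega=\max_{x,y}|f(x)+f(y)-2f(\frac{x+y}2)|$. Fix $N\ge1$, and let $U$ consist of $d$ rows of $N$ items each. For $S\subseteq U$, let $\pi(S)\in[0,1]^d$ record the fraction of each row that lies in $S$.

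If $\one_A+\one_B=\one_{A'}+\one_{B'}$, then the pairs $\pi(A),\pi(B)$ and $\pi(A'),\pi(B')$ have the same midpoint. Hence $f\circ\pi$ has exchange error at most $2\omega$. By Theorem~\ref{thm:exchange}, it is within $2\omega$ of a linear set function $g$.

Average $g$ over all permutations of $U$ that preserve each row. These permutations leave $f\circ\pi$ unchanged, so the distance does not increase. The average has the form $\ell_N\circ\pi$ with $\ell_N$ affine. Thus $|f-\ell_N|\le2\omega$ on the grid $\{0,1/N,\dots,1\}^d$. The functions $\ell_N$ are uniformly bounded on the vertices of the cube, so a subsequence converges uniformly to an affine function $\ell$. By continuity of $f$, we have $|f-\ell|\le2\omega$ on the whole cube.
\end{proof}

\appendix

\section{Missing Proof from Section~\ref{sec:upper} (Upper Bounds)}\label{app:scalar}

\begin{proof}[Proof of Claim~\ref{cla:scalar}]
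Let $s=\Pr[X=0]$ and $b=\Pr[Y<\infty]$. The equation for $Y$ gives
\[
b=1-\tfrac12(s+s^3)=\tfrac12(1-s)q,\qquad\text{where }q=2+s+s^2 .
\]
Take $X$ and $Y$ independent. We evaluate in two ways the quantity
\[
\eta=\E\Bigl[\frac{XY}{1+XY}\,;\ X>0,\ Y<\infty\Bigr],
\]
where the semicolon restricts the expectation to the event that follows it.

First substitute the equation for $X$, and write $Y_0$ for $Y$. The event becomes the event that $Y_0,\dots,Y_D$ are all finite, and the fraction becomes $Y_0/(1+Y_0+\dots+Y_D)$. By symmetry among the $D+1$ variables,
\[
\eta=\E\Bigl[\frac1{D+1}\Bigl(1-\frac1{1+Y_0+\dots+Y_D}\Bigr);\ Y_0,\dots,Y_D<\infty\Bigr].
\]
Therefore $8\eta=2b^2+b^4-\delta$, where
\[
\delta=2\,\E\frac1{1+Y_1+Y_2}+\E\frac1{1+Y_1+Y_2+Y_3+Y_4}\ \ge0 .
\]

Next substitute the equation for $Y$, and write $X_0$ for $X$. The event becomes the event that $X_0$ and at least one of $X_1,\dots,X_D$ are positive, and the fraction becomes $X_0/(X_0+\dots+X_D)$. By symmetry,
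\[
\eta=\E\Bigl[\frac1{D+1};\ \text{at least two of }X_0,\dots,X_D\text{ are positive}\Bigr].
\]
Therefore
\[
8\eta=2(1-s)^2+(1-4s^3+3s^4)=(1-s)^2(3+2s+3s^2).
\]

Comparing the two expressions for $8\eta$, we find
\begin{align*}
16\,\delta&=(1-s)^2\bigl[(1-s)^2q^4+8q^2-16(3+2s+3s^2)\bigr]\\
&=(1-s)^3\bigl[(1-s)q^4-8(2+2s+3s^2+s^3)\bigr].
\end{align*}
Expanding gives
\[
(1-s)q^4=16+16s+24s^2-7s^4-21s^5-14s^6-10s^7-3s^8-s^9 ,
\]
and so
\[
16\,\delta=-s^3(1-s)^3\bigl(8+7s+21s^2+14s^3+10s^4+3s^5+s^6\bigr)\le0 .
\]
Hence $\delta=0$. This forces $Y_1+Y_2=\infty$ almost surely, so $b^2=0$.
\end{proof}

\end{document}
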